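\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,framed}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\R}{\mathbb R}

\title[Radiative shock profiles of arbitrary strength]{Shock profiles of arbitrary strength for the Euler equations with exact radiative transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the structure of a plane shock in a radiating gas, modelled by the Euler equations coupled to the kinetic equation of radiative transfer. Earlier existence results replace the transfer equation by an elliptic approximation. We prove that, with no such approximation, every Lax shock has a profile. The Mach number is arbitrary, and the absorption and scattering coefficients may depend on frequency, density and temperature. For a grey gas without scattering we show that the profile is unique up to translation among all entropy solutions, that its density is strictly increasing, and that it contains at most one subshock. Finally, we prove that for strong shocks with strong radiation the gas just ahead of the subshock is hotter than the final state, and we compute the excess. Thus the classical bound of Zel'dovich and Raizer on the precursor temperature fails for exact transfer.
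\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A polytropic gas that exchanges energy with radiation is described, in slab geometry, by
\begin{align}
&\partial_t\rho+\partial_x(\rho u)=0,\qquad \partial_t(\rho u)+\partial_x(\rho u^2+\rho T)=0,\label{e1}\\
&\partial_t\Big(\frac{\rho T}{\gamma-1}+\frac{\rho u^2}2\Big)+\partial_x\Big(\frac{\gamma\rho uT}{\gamma-1}+\frac{\rho u^3}2\Big)=\langle\kappa(\psi-B_\nu(T))\rangle,\label{e2}\\
&\mu\partial_x\psi=\kappa(B_\nu(T)-\psi)+\kappa_s(\bar\psi-\psi).\label{tr}
\end{align}
Here $\gamma>1$, and $\rho,u,T$ are the density, velocity and temperature. The intensity $\psi$ depends on the direction $\mu\in[-1,1]$ and the frequency $\nu>0$. We write
\[
\langle f\rangle=\int_0^\infty\!\!\int_{-1}^1f\,d\mu\,d\nu,\qquad \bar\psi=\frac12\int_{-1}^1\psi\,d\mu,\qquad B_\nu(T)=\frac{15\sigma}{\pi^4}\frac{\nu^3}{e^{\nu/T}-1},
\]
so that $\int B_\nu(T)\,d\nu=\sigma T^4$. The coefficients $\kappa$ and $\kappa_s$ are functions of $(\nu,\rho,T)$. As in the classical theory \cite{ZR,HB}, light travels instantaneously, and the pressure and energy of the radiation are neglected beside those of the gas. The \emph{shock structure problem} asks whether a given shock of the Euler equations is realized by a travelling wave of \eqref{e1}--\eqref{tr}, whether this wave is unique, and what it looks like.

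The physical picture is due to Zel'dovich and Raizer \cite[Ch.~VII]{ZR}, and to Heaslet and Baldwin \cite{HB}. Radiation heats a precursor ahead of the front. The gas may then cross a discontinuity, the subshock, and behind a strong subshock it cools through a temperature spike. A central assertion of this theory is that the precursor never becomes hotter than the final state. These conclusions were drawn from the Eddington approximation, or from the equivalent replacement of the transfer kernel by one exponential. Either reduces the problem to a planar dynamical system.

The mathematical theory rests on the same approximation. Kawashima and Nishibata \cite{KN} treated a scalar model. Lin, Coulombel and Goudon \cite{LCG} constructed weak profiles for the Euler equations, and Lattanzio, Mascia and Serre \cite{LMS} treated general hyperbolic--elliptic systems. Large amplitudes and the spike were analysed by Coulombel, Goudon, Lafitte and Lin \cite{CGLL} and by Mascia \cite{M}. These two papers are the closest to ours. General convolution kernels were allowed by Chmaj \cite{Ch}, for a scalar Burgers equation with a linear, order preserving source.

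For the exact transfer equation the picture is expected to change. Drake \cite{D} and McClarren and Drake \cite{MD} predicted effects that diffusion cannot produce. The computations of Ferguson, Morel and Lowrie \cite{FML}, for a model that also retains radiation pressure, show a precursor hotter than the final state and a non-monotone radiation energy. To our knowledge, neither existence nor uniqueness of strong profiles, nor either of these effects, has been proved for \eqref{e1}--\eqref{tr}, even for a grey gas.

There are three obstacles. The profile equation is nonlocal, so there is no phase plane. The flow must pass from supersonic to subsonic, where the energy equation degenerates. Finally, along a strong shock the temperature is not a monotone function of the velocity, so the source term does not preserve order.

Our existence proof adapts the treatment of the nonlinear Milne problem by Ghattassi, Huo and Masmoudi \cite{GHM}, which in turn develops \cite{BSS}. They close a finite interval with a mirror, use the conserved energy flux, and obtain exponential decay by bounding an entropy flux by its own dissipation. We use two mirrors and the physical entropy. The new point is a selection rule for the gas velocity. It keeps the shock inside the interval, and the entropy balance shows that it never alters the equations. For large shocks in scalar kinetic models, see \cite{G,CS}.

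In the grey case we start from the second moment relation, also used in \cite{GHM}. Combined with the infinite medium Green function of Case, de Hoffmann and Placzek \cite{CHP}, it gives an exact elliptic equation for the radiative flux. This equation is nonlocal, but it has a comparison principle whether or not the temperature is monotone.

\subsection{Main results}
We make the following assumption throughout.
\begin{framed}
\noindent\textbf{Assumption (K).} The functions $\kappa>0$ and $\kappa_s\ge0$ are measurable in $\nu$ and continuous in $(\rho,T)\in(0,\infty)^2$. For each compact set of states, the maximum $\kappa_1(\nu)$ of $\kappa+\kappa_s$ over this set satisfies $\int\kappa_1(\nu)B_\nu(T)\,d\nu<\infty$ for all $T>0$.
\end{framed}
\noindent We denote by $\kappa_0(\nu)>0$ the minimum of $\kappa$ over the same set.

By Galilean invariance we look for steady solutions. We choose units in which $\rho u=1$ and $\rho u^2+\rho T=1$. This rescales $\sigma$ and the opacities. Then
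\[
\rho=1/u,\qquad T=u(1-u),\qquad 0<u<1 .
\]
The energy flux of the gas is $\mathcal E(u)=\frac{\gamma}{\gamma-1}u(1-u)+\frac12u^2$. It is largest at the sonic velocity $u_*=\gamma/(\gamma+1)>1/2$. The Lax shock with upstream Mach number $M>1$ has the end states
\[
u_-=\frac{\gamma M^2}{1+\gamma M^2}=:u_*+d,\qquad u_+=u_*-d,\qquad T_\pm=u_\pm(1-u_\pm).
\]
Put $E=\mathcal E(u_\pm)$, and note that $E>\mathcal E(1)=1/2$. We have
\[
H(u):=\mathcal E(u)-E=q_*-a(u-u_*)^2,\qquad a=\frac{\gamma+1}{2(\gamma-1)},\quad q_*=ad^2 .
\]
The specific entropy is $S(u,T)=\log u+(\gamma-1)^{-1}\log T$, and $S_\pm=S(u_\pm,T_\pm)$. The radiative flux in the upstream direction is $q=-\langle\mu\psi\rangle$. By \eqref{tr},
\begin{equation}\label{qprime}
q'=\langle\kappa(\psi-B_\nu(T))\rangle .
\end{equation}

\begin{definition}\label{def}
A \emph{profile} is a measurable function $u$ on $\R$, with values in a compact subset of $(0,1)$, such that $u(x)\to u_\pm$ as $x\to\pm\infty$ and
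\begin{equation}\label{prof}
H(u)=q\quad\text{a.e.},\qquad S(u,T)'\ge q'/T\quad\text{in }\mathcal D'(\R).
\end{equation}
Here $\rho=1/u$, $T=u(1-u)$, and $\psi$ is the solution of \eqref{tr} that is bounded for each $\nu$.
\end{definition}
The first relation in \eqref{prof} is conservation of energy. The second is the usual entropy condition.

\begin{theorem}[Existence]\label{t1}
For all $\gamma>1$, $M>1$, $\sigma>0$, and all opacities satisfying (K), there exists a profile. If $\inf_\nu\kappa_0(\nu)>0$ for each compact set of states, then this profile satisfies $|u(x)-u_\pm|\le Ce^{-\alpha|x|}$ for $\pm x>0$, with some $C,\alpha>0$.
\end{theorem}

We call the gas \emph{grey} if $\kappa=\kappa(\rho,T)$ and $\kappa_s=0$. Set $\beta(u)=4\sigma u^3(1-u)^3(2u-1)$, which is $-d(\sigma T^4)/du$.

\begin{theorem}[Uniqueness and shape]\label{t2}
For a grey gas and all $\gamma>1$, $M>1$, $\sigma>0$, the profile is unique up to translation. After a translation it has the following properties.
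\begin{enumerate}
\item[(i)] The velocity is strictly decreasing, and continuous except possibly at $0$. We have $u>u_*$ for $x<0$ and $u<u_*$ for $x>0$. The flux $q$ is positive.
\item[(ii)] If $u_+\ge1/2$, then $T$ is increasing. If $u_+<1/2$, that is, if $\gamma<3$ and $M^2>\frac{3\gamma-1}{\gamma(3-\gamma)}$, then $T$ rises to a peak larger than $T_+$ and then decreases.
\item[(iii)] There is a subshock at $0$ if $\beta(u_*)<\sqrt6\,ad$. There is none if $\beta\ge8ad$ on $[u_+,u_-]$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Overheating of the precursor]\label{t3}
Let the gas be grey, and fix $1<\gamma<2$ and $M^2>\frac{2\gamma-1}{\gamma(2-\gamma)}$. For large $\sigma$ the profile has a subshock at $0$, and as $\sigma\to\infty$,
\begin{align}
T(0-)^4&=T_+^4+\frac{1-2u_+}{8}\,\frac{\log\sigma}{\sigma}+O(1/\sigma),\label{over1}\\
\langle\psi\rangle(0)&=\langle\psi\rangle(+\infty)+\frac{1-2u_+}{4}\log\sigma+O(1).\label{over2}
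\end{align}
Here $1-2u_+>0$. In particular $T(0-)>T_+$, and the radiation energy is not monotone although the flux has one sign.
\end{theorem}

We do not prove uniqueness in the presence of scattering or frequency dependence.

\subsection{Organization}
Section \ref{s2} solves a viscous problem between two mirrors. Section \ref{s3} removes the viscosity and the mirrors and proves Theorem \ref{t1}. Section \ref{s4} derives the elliptic equation for the grey flux and its comparison principle. Theorems \ref{t2} and \ref{t3} are proved in Sections \ref{s5} and \ref{s6}. The appendices contain two facts from linear transport theory.

\section{Existence on a bounded interval}\label{s2}

Let $\eps,L>0$. Adding the viscous stress $(\gamma-1)\eps\rho u'$ to the momentum and energy balances leads to the problem
\begin{equation}\label{slab}
\eps u'=q-H(u),\qquad T=\Theta(u,q),\qquad \psi(\pm L,\mu,\nu)=\psi(\pm L,-\mu,\nu),
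\end{equation}
coupled to \eqref{tr} on $[-L,L]$ with $\rho=1/u$. Here
\begin{equation}\label{Theta}
\Theta(u,q)=u(1-u)+(\gamma-1)(q-H(u))=(\gamma-1)\big(E+q-u+\tfrac12u^2\big).
\end{equation}
The mirrors give $q(\pm L)=0$. Since $E>1/2$, we have $\Theta(u,0)>0$ for every real $u$.

Define the brightness temperature $\theta(x,\mu,\nu)$ by $\psi=B_\nu(\theta)$. Let $\eta_\nu$ be the concave function with $\eta_\nu(0)=0$ and $\eta_\nu'(B_\nu(\theta))=1/\theta$. Then $\int\eta_\nu(B_\nu(T))\,d\nu=\frac43\sigma T^3$. The total entropy flux and the radiative dissipation are
\[
\Sigma=S(u,T)+\langle\mu\eta_\nu(\psi)\rangle,\qquad
D=\Big\langle\kappa(\psi-B_\nu(T))\Big(\frac1T-\frac1\theta\Big)\Big\rangle\ge0 .
\]
At a mirror, $\Sigma$ equals $\Sigma_0(u):=S(u,\Theta(u,0))$. Since $\Sigma_0'(u)=-(\gamma-1)H(u)/(u\,\Theta(u,0))$,
\begin{equation}\label{Sigma0}
\Sigma_0\le S_+\text{ on }(0,u_*],\qquad \Sigma_0\ge S_-\text{ on }[u_*,\infty),\qquad S_-<\Sigma_0(u_*)<S_+ .
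\end{equation}

\begin{theorem}\label{t4}
There are $c_0,\bar T>0$, depending only on $\gamma,M,\sigma$, such that for all $\eps,L>0$ problem \eqref{slab} has a solution with $u\in C^2$, $c_0\le u<1$ and $c_0\le T\le\bar T$. It satisfies
\begin{gather}
S_-\le\Sigma\le S_+,\qquad \Sigma'\ge\frac{(\gamma-1)\eps\,u'^2}{uT}+D,\qquad S(u,T)'\ge \frac{q'}T,\label{ent}\\
u(0)<u_*\ \Rightarrow\ u(L)=u_*,\qquad u(0)>u_*\ \Rightarrow\ u(-L)=u_* .\label{phase}
\end{gather}
\end{theorem}

\subsection{Selection of the velocity}
If $q$ is large, every solution of the Riccati equation in \eqref{slab} may blow up. We therefore allow the flux to be reduced by a factor $\lambda$.

\begin{lemma}\label{ric}
There is a continuous map $q\mapsto(\lambda,u)$ from $C([-L,L])$ to $(0,1]\times C^1([-L,L])$ such that
\[
\eps u'=\lambda q-H(u),\qquad u(-L)\ge u_*\ge u(L),
\]
and \eqref{phase} holds. If $\lambda<1$, then $u(-L)=u(L)=u_*$.
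\end{lemma}

\begin{proof}
Define
\[
\frac1\lambda=\max\Big\{1,\ \sup_{0\ne\varphi\in H^1(-L,L)}\frac{\int q\varphi^2}{\int(\eps^2a^{-1}\varphi'^2+q_*\varphi^2)}\Big\}.
\]
Then $\lambda$ is continuous in $q$, and the form $I(\varphi)=\int(\eps^2a^{-1}\varphi'^2+(q_*-\lambda q)\varphi^2)$ is nonnegative on $H^1$. Let $\varphi_1$ and $\varphi_2$ solve $\eps^2\varphi''=a(q_*-\lambda q)\varphi$ with $(\varphi,\varphi')=(1,0)$ at $-L$ and at $L$, respectively.

Both are positive. Indeed, suppose $\varphi_1(x_1)=0$. Then $\varphi_11_{x<x_1}$ minimizes $I$, so it solves the Neumann problem. This forces $\varphi_1'(x_1)=0$, which is impossible. The same argument applies to $\varphi_2$.

The functions $u_i=u_*-\eps\varphi_i'/(a\varphi_i)$ solve $\eps u'=\lambda q-H(u)$, and $u_1(-L)=u_2(L)=u_*$. From $0\le I(\varphi_1)=\eps^2a^{-1}\varphi_1(L)\varphi_1'(L)$ we get $u_1(L)\le u_*$, and hence $u_1\le u_2$ everywhere. If $\lambda<1$, the supremum above is attained, so $0$ is a Neumann eigenvalue and $u_1=u_2$.

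Let $u$ be the solution whose value at $0$ is the point of $[u_1(0),u_2(0)]$ closest to $u_*$. It lies between $u_1$ and $u_2$ and depends continuously on $q$. If $u(0)<u_*$ then $u=u_2$, and if $u(0)>u_*$ then $u=u_1$. All the claims follow.
\end{proof}

\subsection{Existence and entropy estimate}
\begin{proof}[Proof of Theorem \ref{t4}]
Let $\bar T=\max\{1/4,(\gamma-1)E\}$. Choose $c_0>0$ so small that
\begin{equation}\label{c0}
0<u<1,\quad 0<T\le\bar T,\quad S(u,T)\ge S_--\sigma\bar T^3\quad\Longrightarrow\quad u,T\ge c_0 .
\end{equation}

\emph{Step 1: A fixed point.} Given $(u,T)\in C([-L,L])^2$, solve \eqref{tr} between the mirrors with two truncations. In the opacities, project $(u,T)$ onto $[c_0,1]\times[c_0,\bar T]$. In $B_\nu$, project $T$ onto $[0,\bar T]$, with $B_\nu(0)=0$. By Lemma \ref{trans}, the flux $q$ depends continuously on $(u,T)$ and lies in a fixed bounded subset of $C^1$. Lemma \ref{ric} gives $(\lambda,\tilde u)$, and we put $\tilde T=\Theta(\tilde u,\lambda q)$.

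The map $(u,T)\mapsto(\tilde u,\tilde T)$ is continuous and has relatively compact range. By Schauder's theorem it has a fixed point. By \eqref{Theta}, this fixed point satisfies
\begin{equation}\label{odes}
(\gamma-1)\eps u'=T-u(1-u),\qquad \frac{T'}{\gamma-1}=\lambda q'-(1-u)u' .
\end{equation}

\emph{Step 2: Pointwise bounds.} Both $u$ and $T$ are positive at $-L$. In particular $\psi>0$ everywhere. Suppose $\min(u,T)$ has a first zero. If $T=0$ there, then $q'=\langle\kappa\psi\rangle>0$ and $(1-u)u'\le0$, so $T'>0$. If $u=0<T$ there, then $u'>0$. Both are impossible, so $u,T>0$.

Wherever $u\ge1$ we now have $u'>0$. Since $u(L)\le u_*$, it follows that $u<1$. Hence $T(\pm L)\le(\gamma-1)E$. At an interior maximum with $T>\bar T$ we would have $q'\le0$, because $\psi\le B_\nu(\bar T)$, and $u'>0$, because $T>1/4$. Then $T'<0$ by \eqref{odes}, a contradiction. So $T\le\bar T$, and the truncation in $B_\nu$ is inactive.

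\emph{Step 3: Entropy.} From \eqref{odes},
\[
T\,S(u,T)'=\lambda q'+(\gamma-1)\eps u'^2/u .
\]
Since $\theta\ge\min T>0$, we may multiply \eqref{tr} by $1/\theta=\eta_\nu'(\psi)$ and integrate. The scattering term is $\langle\kappa_s(\bar\psi-\psi)(\eta_\nu'(\psi)-\eta_\nu'(\bar\psi))\rangle\ge0$. With \eqref{qprime} we obtain
\begin{equation}\label{entl}
\big(S(u,T)+\lambda\langle\mu\eta_\nu(\psi)\rangle\big)'\ge\frac{(\gamma-1)\eps u'^2}{uT}+\lambda D .
\end{equation}
If $\lambda<1$, the function differentiated on the left equals $\Sigma_0(u_*)$ at both ends. Then $u\equiv u_*$, and the equation at $x=L$ reads $0=-q_*$, which is false. Hence $\lambda=1$.

Now \eqref{ent} follows from \eqref{entl} and \eqref{Sigma0}. Finally $|\langle\mu\eta_\nu(\psi)\rangle|\le\sigma\bar T^3$, so $u,T\ge c_0$ by \eqref{c0}. The truncation in the opacities is therefore inactive too.
\end{proof}

\section{Existence and decay on the line}\label{s3}

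For $s\le q_*$, the equation $H(u)=s$ has the supersonic root $U_-(s)$ and the subsonic root $U_+(s)$, where
\[
U_\mp(s)=u_*\pm\sqrt{(q_*-s)/a}.
\]
The subsonic root is the hotter one:
\begin{equation}\label{hotter}
U_+(1-U_+)-U_-(1-U_-)=(2u_*-1)(U_--U_+)\ge0 .
\end{equation}

\begin{lemma}\label{chi}
Let $u$ take values in a compact subset of $(0,1)$ and satisfy \eqref{prof}. Then $\chi=1_{\{u<u_*\}}$ is nondecreasing, up to a null set, on each component of $\{q<q_*\}$.
\end{lemma}

\begin{proof}
The flux is Lipschitz by Lemma \ref{trans}, and the claim is local. Near a point where $U_-(q)\ge1$, we have $\chi=1$. Near any other point, both roots lie in $(0,1)$. Along either branch $dS/dq=1/T$. So by \eqref{hotter}, the entropy of $U_+(q)$ exceeds that of $U_-(q)$ by a smooth function $\Delta(q)>0$. The product rule gives $S(u,T)'-q'/T=\Delta(q)\chi'$, and hence $\chi'\ge0$.
\end{proof}

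\subsection{Existence}
\begin{proof}[Proof of Theorem \ref{t1}, existence]
Let $(u_n,T_n,\psi_n)$ be given by Theorem \ref{t4} with $L=n$ and $\eps=1/n$.

\emph{Step 1: Compactness.} By \eqref{ent}, $\|\eps u_n'\|_{L^2}^2\le C\eps$. Also $q_n$ and $q_n'$ are uniformly bounded. The function $w=u_n-u_*$ satisfies $\eps w''=q_n'+(aw^2)'$. Multiplying by $\operatorname{sgn}w$ shows that
\[
a|w|w-\eps|w|'-Cx
\]
is nonincreasing. It is locally bounded, uniformly in $n$. By Helly's theorem, a subsequence satisfies $u_n\to u$ and $\eps u_n'\to0$ almost everywhere.

Then $T_n\to T=u(1-u)\ge c_0$ almost everywhere. By Lemma \ref{trans}, $\psi_n$ converges to the corresponding solution of \eqref{tr} on $\R$. Dominated convergence gives \eqref{prof} and
\begin{equation}\label{entR}
S_-\le\Sigma\le S_+,\qquad \Sigma'\ge D .
\end{equation}

\emph{Step 2: The limit $\Sigma$ is not constant.} Suppose it is. Then $D=0$, so $\psi=B_\nu(T)$, $q=0$ and $\Sigma=S(u,T)$. Thus $u\equiv u_+$ or $u\equiv u_-$.

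Consider the first case. On $[-1,1]$, the functions $q_n$ and $\langle\mu\eta_\nu(\psi_n)\rangle$ tend to $0$ uniformly. The monotone functions $\Sigma_n$ tend to $S_+$ uniformly there. At a point of $[-1,1]$ with $u_n=u_*$ we would have $\Sigma_n=\Sigma_0(u_*)+o(1)$, contrary to \eqref{Sigma0}. So $u_n<u_*$ on $[-1,1]$ for large $n$. By \eqref{phase}, $u_n(n)=u_*$, and therefore
\[
\Sigma_n(0)\le\Sigma_n(n)=\Sigma_0(u_*)<S_+ .
\]
This is a contradiction. The second case is excluded in the same way, using the left mirror.

\emph{Step 3: End states.} Recall that $\partial_TB_\nu$ is increasing in $T$. Separate the sets $\{|\theta-T|\le\delta\}$ and $\{\kappa_0(\nu)<\delta\}$ from the rest. This gives
\[
|q|\le\langle|\psi-B_\nu(T)|\rangle\le C\delta+2\int_{\kappa_0<\delta}B_\nu(\bar T)\,d\nu+C\delta^{-2}D
\]
for every $\delta>0$. Since $D$ is integrable and $q$ is Lipschitz, $q\to0$ at $\pm\infty$.

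By Lemma \ref{chi}, $\chi$ is constant near each end. So at each end $u$ tends to one of $u_\pm$. By Lemma \ref{trans}, applied to translates, $\Sigma$ tends to the corresponding value $S_\pm$. As $\Sigma$ is nondecreasing and not constant, $u(\pm\infty)=u_\pm$.
\end{proof}

\subsection{Exponential decay}
\begin{proof}[Proof of Theorem \ref{t1}, decay]
Now $\kappa$ is bounded below. The Cauchy--Schwarz inequality gives
\[
q^2\le\langle\partial_TB_\nu(\bar T)\rangle\,\langle(\psi-B_\nu(T))(\theta-T)\rangle\le CD .
\]
By concavity,
\[
\Big|\eta_\nu(\psi)-\eta_\nu(B_\nu(T))-\frac{\psi-B_\nu(T)}T\Big|\le(\psi-B_\nu(T))\Big(\frac1T-\frac1\theta\Big),
\]
so $\Sigma=S(u,T)-q/T+O(D)$. For large $x$ we have $u=U_+(q)$, and $S(u,T)-S_+-q/T=O(q^2)$ because $dS/dq=1/T$. Hence
\[
0\le S_+-\Sigma\le CD\le C\Sigma' .
\]
It follows that $S_+-\Sigma(x)$ decays exponentially, and so does $\int_x^\infty q^2\le C(S_+-\Sigma(x))$. Since $q$ is Lipschitz, $q$ and $u-u_+$ decay exponentially. The argument at $-\infty$ is the same.
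\end{proof}

\section{An elliptic equation for the grey flux}\label{s4}

From now on the gas is grey. We integrate $\psi$ over $\nu$ and use the optical depth $\int\kappa\,dx$ as the variable, still called $x$. This change is bi-Lipschitz, and the original variable is recovered from $u$ by integrating $1/\kappa$. So it suffices to prove Theorems \ref{t2} and \ref{t3} in the new variable, where
\[
\mu\psi'=B-\psi,\qquad B=\sigma T^4 .
\]
With $N=\int_{-1}^1\psi\,d\mu$ and $K=\int_{-1}^1\mu^2\psi\,d\mu$, we have
\begin{equation}\label{mom}
q'=N-2B,\qquad K'=q .
\end{equation}

\subsection{The exact closure}
Let $e_\mu(x)=e^{-|x|/\mu}/(2\mu)$. Then $N=2\int_0^1e_\mu*B\,d\mu$ and $K=2\int_0^1\mu^2e_\mu*B\,d\mu$. In particular $N$ is H\"older continuous of exponent $1/2$. Define
\[
g(\mu)=\frac1{(1-\mu\operatorname{artanh}\mu)^2+\pi^2\mu^2/4},\qquad G=\int_0^1g(\mu)e_\mu\,d\mu .
\]
The function $g$ is positive and bounded, and $g(\mu)=1+O(\mu^2)$. Together with Lemma \ref{disp} this gives
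\begin{equation}\label{Glog}
G>0,\qquad \int G=\tfrac45,\qquad G(x)=\tfrac12\log_+(1/|x|)+O(1).
\end{equation}

\begin{lemma}\label{closure}
For every bounded $B$,
\begin{equation}\label{clo}
q'+G*q'+2B=3K .
\end{equation}
\end{lemma}

\begin{proof}
Each term is the convolution of $B$ with a finite measure, so we may compare Fourier multipliers. Put $s=\xi^{-2}$ and $\ell(s)=\int_0^1\mu^2(s+\mu^2)^{-1}d\mu$. The multipliers of $B\mapsto q'$ and $B\mapsto K$ are $-2\ell$ and $2s\ell$. Also $\widehat G(\xi)=\int_0^1g(\mu)s(s+\mu^2)^{-1}d\mu$. So \eqref{clo} is the identity $1/\ell=1+3s+\widehat G$ of Lemma \ref{disp}.
\end{proof}

Dropping $G$ from \eqref{clo} gives the Eddington approximation. The extra term is elliptic. Indeed $-(e_\mu*w)''=\mu^{-2}(w-e_\mu*w)$, so
\begin{equation}\label{L}
\cL w:=-(G*w)''=\int_0^\infty\big(2w(x)-w(x+y)-w(x-y)\big)m(y)\,dy,
\end{equation}
where $m=\int_0^1g(\mu)\mu^{-2}e_\mu\,d\mu$. For merely bounded $w$, the integral is the limit of $\int_\delta^\infty$ in distributions. On $(0,\infty)$ we have $0<m(y)\le Cy^{-2}$. Being a mixture of decaying exponentials, $m$ is strictly decreasing and log-convex. Differentiating \eqref{clo} gives
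\begin{equation}\label{ell}
-q''+\cL q+3q=2B',\qquad\text{equivalently}\qquad N'=3q+\cL q .
\end{equation}

\subsection{Comparison principle}
Let $b_\pm(s)=\sigma\big[U_\pm(s)(1-U_\pm(s))\big]_+^4$ for $s\le q_*$. Extend both functions by their common value $B_*=b_\pm(q_*)$ for $s>q_*$. They are bounded and H\"older continuous of exponent $1/2$, and $b_+\ge b_-$ by \eqref{hotter}. Put $b(x,s)=b_\pm(s)$ for $\pm x>0$, and
\[
\cA q=-\big(q'+G*q'+2b(x,q)\big)'+3q .
\]
The next lemma is an $L^1$ argument of Kato type. It needs no monotonicity of $b_\pm$.

\begin{lemma}\label{comp}
If $p_1,p_2$ are bounded Lipschitz functions with $\cA p_1\le\cA p_2$ in $\mathcal D'(\R)$, then $p_1\le p_2$.
\end{lemma}

\begin{proof}
Let $w=p_1-p_2$ and $f=b(x,p_1)-b(x,p_2)$, so that $f^2\le C|w|$. Let $\Phi$ be the convex function with $\Phi(0)=0$ and $\Phi'(r)=\min(r_+/\delta,1)$. Test the inequality with $\Phi'(w)\zeta$, where $0\le\zeta\in C_c^\infty$.

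The terms containing $\Phi''$ satisfy
\[
\int\Phi''(w)\,w'(w'+2f)\,\zeta\ge-\frac1\delta\int_{0<w<\delta}f^2\zeta\ge-C\int_{0<w<\delta}\zeta ,
\]
and the last integral tends to $0$ with $\delta$. By convexity, $\Phi'(w)(w-e_\mu*w)\ge\Phi(w)-e_\mu*\Phi(w)$. So the nonlocal term is at least $\int\Phi(w)\cL\zeta$. Letting $\delta\to0$, we obtain
\[
3\int w_+\zeta\le\int w_+(\zeta''+G*\zeta'')+C\int w_+^{1/2}|\zeta'| .
\]
Take $\zeta=\zeta_0(x/R)^2$, where $\zeta_0\in C_c^\infty$ equals $1$ near $0$. By Young's inequality, the right side is at most $\int w_+\zeta+C/R$. Letting $R\to\infty$ gives $w_+=0$.
\end{proof}

\section{Uniqueness and shape of the grey profile}\label{s5}

\subsection{Uniqueness}
\begin{proof}[Proof of Theorem \ref{t2}, uniqueness]
Let $u$ be any profile. We first show that it changes branch exactly once. The sonic set $Z=\{q=q_*\}$ is compact. Let $z\in Z$. It is a global maximum of $q$. The function $q'=N-2B$ is essentially continuous at $z$, so
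\begin{equation}\label{Nz}
N(z)=2B_* .
\end{equation}

For almost all $y<x$,
\[
B(x)\ge B(y)-C(x-y)^{1/2}.
\]
If $\chi(y)\le\chi(x)$, this follows from $b_+\ge b_-$ and H\"older continuity. Otherwise $[y,x]$ meets $Z$ by Lemma \ref{chi}, and both values are within $C(x-y)^{1/2}$ of $B_*$. By \eqref{mom} we deduce $q'(x)-q'(y)\le C(x-y)^{1/2}$, and hence
\[
2q(x)-q(x+y)-q(x-y)\ge-Cy^{3/2}\qquad(y>0).
\]
In the formula \eqref{L} for $\cL q$, the part $y<\delta$ is therefore at least $-C\sqrt\delta$. The part $y>\delta$ is continuous in $x$ and nonnegative at $z$. By \eqref{ell}, for every $\epsilon>0$,
\begin{equation}\label{Nprime}
N'\ge3q_*-\epsilon\quad\text{in a neighbourhood of }z .
\end{equation}
Together with \eqref{Nz}, this shows that $z$ is isolated in $Z$.

Suppose $\chi=0$ just to the right of $z$. There $B<B_*$ and $N>2B_*$, so $q'>0$, which contradicts $q\le q_*$. Suppose $\chi=1$ just to the left of $z$. There $B>B_*$, since $u_*>1/2$, and $N<2B_*$. So $q'<0$, again a contradiction. By Lemma \ref{chi}, $\chi=0$ on the component of $\{q<q_*\}$ to the left of $z$, and $\chi=1$ on the component to its right. Hence $Z$ has at most one point. If $Z$ is empty, $\chi$ is monotone by Lemma \ref{chi}.

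In both cases, after a translation,
\begin{equation}\label{switch}
u=U_\pm(q)\quad\text{and}\quad q<q_*\qquad\text{for }\pm x>0 .
\end{equation}
Thus $B=b(x,q)$, and \eqref{ell} says that $\cA q=0$. Lemma \ref{comp} determines $q$, and \eqref{switch} determines $u$.
\end{proof}

\subsection{Monotonicity}
\begin{proof}[Proof of Theorem \ref{t2}, (i) and (ii)]
Since $\cA0=-2(b_+(0)-b_-(0))\delta_0\le0$, Lemma \ref{comp} gives $q\ge0$. Also $q\not\equiv0$, because $\cA0\ne0$. The functions $b_\pm$ are smooth on $[0,q_*)$, and the map $B\mapsto N$ preserves local $C^k$ regularity. So \eqref{mom} and \eqref{switch} show that $q$ is smooth away from $0$. By \eqref{ell},
\begin{equation}\label{crit}
\cL q+3q=q''\qquad\text{at every critical point }x\ne0\text{ of }q .
\end{equation}
This excludes both a zero and a global maximum at $x\neq0$. Hence $q>0$, and its maximum is attained only at $0$.

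Define
\[
p(x)=\max_{y\le x}q(y)\quad(x\le0),\qquad p(x)=\max_{y\ge x}q(y)\quad(x\ge0).
\]
We claim that $p=q$. Otherwise $p-q$ has a positive maximum at some $x_1\ne0$. Only \eqref{crit} will be used, so we may assume $x_1>0$. Let $c=p(x_1)>0$, and pick $x_2>x_1$ with $q(x_2)=c$. Then $p=c$ near $x_1$ and on $[x_1,x_2]$. The point $x_1$ is a local minimum of $q$, and $x_2$ is a local maximum. Since $p\ge q$ with equality at $x_2$, \eqref{crit} gives
\begin{equation}\label{x2}
\cL p(x_2)\le\cL q(x_2)\le-3c .
\end{equation}

For $i=1,2$, write $-\cL p(x_i)=J_i-\tilde J_i$, where
\[
J_i=\int_{-\infty}^{x_1}(p(y)-c)\,m(x_i-y)\,dy,\qquad \tilde J_i=\int_{x_2}^\infty(c-p(y))\,m(y-x_i)\,dy .
\]
These integrals converge absolutely, because $q\le p\le c$ near $x_2$. As $m$ is strictly decreasing, $0<\tilde J_1<\tilde J_2$. By \eqref{x2}, $J_2>0$.

There is $y_0<0$ such that $p\le c$ on $(-\infty,y_0)$ and $p\ge c$ on $(y_0,x_1)$. The ratio $r(y)=m(x_1-y)/m(x_2-y)$ is at least $1$, and it is nondecreasing by log-convexity. Hence $J_1\ge r(y_0)J_2\ge J_2$. We conclude that
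\begin{equation}\label{strict}
\cL p(x_1)<\cL p(x_2)\le-3c .
\end{equation}
On the other hand $(\cL+3)q(x_1)\ge0$ by \eqref{crit}. So $(\cL+3)(p-q)(x_1)<0$, which is impossible at a positive maximum. This proves $p=q$.

If $q$ were equal to a constant $c$ on an interval, we could apply the derivation of \eqref{strict} to two interior points. But $\cL q=-3c$ at both, by \eqref{crit}. So $q$ is strictly increasing for $x<0$ and strictly decreasing for $x>0$. With \eqref{switch}, this proves (i).

For (ii), note that $u(1-u)$ increases as $u$ decreases to $1/2$ and decreases afterwards. By \eqref{hotter}, $T$ can only jump upwards at $0$. So (ii) follows from (i).
\end{proof}

\subsection{The subshock}
\begin{proof}[Proof of Theorem \ref{t2}, (iii)]
The profile is continuous exactly when $q(0)=q_*$. Assume this, and let $w=u_*-u>0$ for $x>0$. By \eqref{mom}, \eqref{Nz} and \eqref{Nprime}, as $x\downarrow0$,
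\[
(aw^2)'=2(B-B_*)-(N-2B_*)\le(2\beta(u_*)+o(1))\,w-(3q_*-o(1))\,x .
\]
In particular $w'$ is bounded above, so $c=\limsup_{x\downarrow0}w/x$ is finite. Integration gives $ac^2\le\beta(u_*)c-\frac32q_*$. This requires $\beta(u_*)^2\ge6aq_*=6a^2d^2$, and the first claim follows.

Next assume $\beta\ge8ad$ on $[u_+,u_-]$, and let $p=q_*\operatorname{sech}^2(x/4)$. Then $U_\pm(p)=u_*-d\tanh(x/4)$ for $\pm x>0$, so $b(x,p)'\ge2p$. Also $-p''\le p/8$. From $p(x-y)\le e^{|y|/2}p(x)$ we get $e_\mu*p\le2p$, and so $-G*p''\le p/5$. Therefore
\[
\cA p\le\big(\tfrac18+\tfrac15-4+3\big)p\le0 .
\]
By Lemma \ref{comp}, $q(0)\ge p(0)=q_*$.
\end{proof}

\section{Overheating of the precursor}\label{s6}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $\sigma\ge2$. The constants $c,C$ depend only on $\gamma$ and $M$. The hypothesis means that $u_+<1-u_*$. So $1-u_+\in(u_*,u_-)$ is a supersonic velocity with temperature $T_+$. Put
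\[
B_+=\sigma T_+^4,\qquad q_1=H(1-u_+)=\tfrac12(1-2u_+)\in(0,q_*).
\]
Since $u(1-u)-T_+=(u-u_+)(1-u_+-u)$, we have
\begin{equation}\label{bs}
b_+(s)-B_+\ge c\sigma s,\qquad b_-'(s)\ge c\sigma\qquad(0\le s<q_*),\qquad b_-(q_1)=B_+ .
\end{equation}
Also $|q'|\le C\sigma$ by \eqref{mom}. Since $K(+\infty)=\frac23B_+$, identity \eqref{clo} reads
\begin{equation}\label{main}
q'+G*q'+2(B-B_+)=-3\int_x^\infty q .
\end{equation}
By Theorem \ref{t2}, $G*q'=R-P$, where
\[
R(x)=\int_{-\infty}^0G(x-y)|q'(y)|\,dy,\qquad P(x)=\int_0^\infty G(x-y)|q'(y)|\,dy .
\]

\emph{Step 1: The spike has width $1/\sigma$.} Integrating \eqref{main} over $(0,\infty)$ gives $2\int_0^\infty(B-B_+)\le q(0)+G*q(0)\le2q_*$. By \eqref{bs}, $\sigma\int_0^\infty q\le C$. After an integration by parts, this yields $\int_0^\infty\log(1+\sigma y)|q'(y)|\,dy\le C$. By \eqref{Glog},
\begin{align}
G(x-y)&\le\tfrac12\log\sigma+\tfrac12\log_+\tfrac1{\sigma|x-y|}+C,\label{Gup}\\
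G(x-y)&\ge\tfrac12\log\sigma-\tfrac12\log(1+\sigma|x|)-\tfrac12\log(1+\sigma|y|)-C.\notag
\end{align}
Using $|q'|\le C\sigma$ and $\int_0^\infty|q'|=q(0)$, we obtain
\begin{equation}\label{P}
-C-C\log(1+\sigma|x|)\le P(x)-\tfrac12q(0)\log\sigma\le C .
\end{equation}

\emph{Step 2: The flux is almost constant ahead of the subshock.} For $x<0$ we have $q'\ge0$, and $B$ is increasing. By \eqref{main} and \eqref{P},
\begin{equation}\label{Bup}
B(0-)-B_+\le\tfrac14q(0)\log\sigma+C .
\end{equation}
Integrating \eqref{main} over $[-3,-2]$ gives $B(-2)-B_+\ge-C$. So \eqref{bs} implies
\begin{equation}\label{q1}
|q(x)-q_1|\le C\frac{\log\sigma}\sigma\qquad(-2\le x\le0).
\end{equation}
In particular $q(0)<q_*$ for large $\sigma$, so there is a subshock. We may also replace $q(0)$ by $q_1$ in \eqref{P} and \eqref{Bup}. By \eqref{Gup} and \eqref{q1},
\[
0\le R(x)\le C+\tfrac12\big(q(0)-q(-2)\big)\log\sigma\le C\qquad(-1\le x\le0).
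\]
Now \eqref{main} gives $N(0)=2B_++P(0)+O(1)=2B_++\frac12q_1\log\sigma+O(1)$. This is \eqref{over2}.

\emph{Step 3: The gas follows the radiation.} On $[-1,0)$ let $z=\frac14q_1\log\sigma-(B-B_+)$. We know that $z(0-)\ge-C$ and $z(-1)\le C\log\sigma$. By \eqref{bs}, $z'\le-c\sigma q'$. Inserting \eqref{main} and \eqref{P}, we find
\[
z'\le-c\sigma\big(2z-C-C\log(1+\sigma|x|)\big).
\]
Gronwall's lemma gives
\[
z(0-)\le Ce^{-2c\sigma}\log\sigma+C\int_0^\infty e^{-2ct}\big(1+\log(1+t)\big)\,dt\le C .
\]
Thus $B(0-)=B_++\frac14q_1\log\sigma+O(1)$, which is \eqref{over1}.
\end{proof}

\begin{rem}
If $G$ is replaced by $0$, then \eqref{main} with $q>0$ and $q'(0-)\ge0$ gives $T(0-)<T_+$. This is the bound of Zel'dovich and Raizer. The overheating comes from the logarithmic singularity of $G$, that is, from rays that cross the thin spike almost tangentially.
\end{rem}

\appendix
\section{The linear transfer equation}

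\begin{lemma}\label{trans}
Consider \eqref{tr} on $\R$, or on $[-L,L]$ with mirrors. Let $T(x)\in[0,\bar T]$, $\kappa(x,\nu)$ and $\kappa_s(x,\nu)\ge0$ be given measurable functions with $\kappa_0\le\kappa\le\kappa+\kappa_s\le\kappa_1$, where $\kappa_0,\kappa_1$ are as in (K).
\begin{enumerate}
\item[(a)] There is exactly one solution that is bounded for each $\nu$. It satisfies $B_\nu(\inf T)\le\psi\le B_\nu(\sup T)$, and it is positive unless $T=0$ almost everywhere.
\item[(b)] We have $|q|+|q'|\le2\int(1+\kappa_1)B_\nu(\bar T)\,d\nu$. If the data are continuous in $x$, then $q\in C^1$.
\item[(c)] Let a sequence of such data converge for almost every $x$, on a fixed domain or on intervals exhausting $\R$. Then for each $\nu$ and $\mu\ne0$ the solutions converge, locally uniformly in $x$, to the solution for the limiting data.
\end{enumerate}
\end{lemma}

\begin{proof}
Repeated even reflection of the data across $\pm L$ reduces the case of mirrors to that of the line. On the line, a bounded solution is a fixed point of
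\[
\psi\mapsto\int_0^\infty\big(\kappa B_\nu(T)+\kappa_s\bar\psi\big)(x-\mu t)\exp\Big(-\int_0^t(\kappa+\kappa_s)(x-\mu t')\,dt'\Big)dt .
\]
For fixed $\nu$, this map preserves order and is a contraction in $L^\infty$ with ratio $1-\kappa_0/\kappa_1$. The constants $B_\nu(\inf T)$ and $B_\nu(\sup T)$ are a subsolution and a supersolution. This gives (a), and (b) follows from \eqref{qprime}.

For (c), each iterate starting from $0$ converges pointwise by dominated convergence, and the contraction ratio is uniform. So the solutions converge pointwise. The convergence is locally uniform because $|\mu\partial_x\psi|\le\kappa_1B_\nu(\bar T)$.
\end{proof}

\section{The dispersion function}

The following identity is the Fourier form of the plane source solution in \cite{CHP}. We include a proof.

\begin{lemma}\label{disp}
Let $\ell(s)=\int_0^1\mu^2(s+\mu^2)^{-1}d\mu$. Then $\int_0^1g\,d\mu=4/5$, and for $s>0$,
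\[
\frac1{\ell(s)}=1+3s+\int_0^1\frac{s\,g(\mu)}{s+\mu^2}\,d\mu .
\]
\end{lemma}

\begin{proof}
The function $\ell$ is holomorphic on $\mathbb C\setminus[-1,0]$. It has no zero there: its imaginary part is nonzero off the real axis, and the integrand has a fixed sign for $s>0$ and for $s<-1$. Its boundary values are
\[
\ell(-\mu^2\pm i0)=1-\mu\operatorname{artanh}\mu\mp i\pi\mu/2 .
\]
Moreover $\ell\to1$ at $s=0$ and $\ell\to\infty$ at $s=-1$. So $1/\ell$ is bounded near the cut, and $\operatorname{Im}(1/\ell)(-\mu^2+i0)=\pi\mu g(\mu)/2$. At infinity, $1/\ell=3s+\frac95+O(1/s)$. Cauchy's formula gives
\[
\frac1{\ell(s)}=3s+\frac95-\int_0^1\frac{\mu^2g(\mu)}{s+\mu^2}\,d\mu .
\]
Letting $s\downarrow0$ yields $\int_0^1g\,d\mu=4/5$, and the stated formula follows.
\end{proof}

\end{document}
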